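# The Poisson boundaries of Thompson's groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We identify the Poisson boundary of every random walk with finite first moment on Thompson's groups $F$ and $T$: it is the space of limit configurations of slope jumps. In particular, the two boundaries of $F$ constructed by Kaimanovich coincide, and both are the full Poisson boundary. We also identify the boundary for $T$ and $V$ under finite entropy and a logarithmic moment, and for minimal proximal groups of piecewise affine circle homeomorphisms under finite entropy and a finite mean number of breakpoints.

## 1. Introduction

Let $\mathrm{PL}_+(S^1)$ be the group of orientation-preserving piecewise affine homeomorphisms of $S^1=\mathbb R/\mathbb Z$ with finitely many breakpoints, and let $D=\mathbb Z[\frac12]/\mathbb Z$. Thompson's group $T$ consists of the elements that preserve $D$ and have breakpoints in $D$ and slopes in $2^{\mathbb Z}$. The group $F$ is the stabiliser of $0$ in $T$; see [CFP].

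Given a probability measure $\mu$, let $g_1,g_2,\dots$ be independent with law $\mu$, and put $w_n=g_1\cdots g_n$. Throughout, $G$ is the group generated by $\operatorname{supp}\mu$. A measure on a group is *nondegenerate* if its support generates that group as a semigroup. Moments refer to a word metric.

For $g\in\mathrm{PL}_+(S^1)$, define the jump of $g^{-1}$ at $y$ by
$$C_g(y)=\log_2 (g^{-1})'(y+)-\log_2 (g^{-1})'(y-).$$
The *limit configuration* $C_\infty(y)$ is the eventual value of $C_{w_n}(y)$ if this sequence is eventually constant, and a symbol $*$ otherwise. Here $y$ ranges over a countable $G$-invariant set containing all breakpoints. For $G\le T$ we take this set to be $D$.

Besides this *circle version*, there are two variants for $F$. The *interval version* discards the coordinate $y=0$. The *line version*, used in [K3], records the jumps after the standard conjugation of $(0,1)$ to $\mathbb R$, recalled in Section 3.

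### Previous results

Kaimanovich [K3] constructed two nontrivial quotients of the Poisson boundary for finitely supported nondegenerate walks on $F$. The first is $C_\infty$. The second is the *end field*, which assigns to each dyadic $y\in(0,1)$ the end of the Schreier graph to which $w_n^{-1}y$ converges. He left open how the two are related and whether either is maximal, writing that "it is not excluded that both these $\mu$-boundaries might in fact coincide with the full Poisson boundary". (His right-action convention is converted to ours by $g\mapsto g^{-1}$.)

The other known results are as follows.

- Mishchenko [Mi] gave another proof of nontriviality. Stankov [S1, S2] extended nontriviality and convergence to ends to finite first moment.
- Gilabert Vio, Kravaris and Silva [GKS] proved that the circle is not the Poisson boundary of $T$ for nondegenerate measures of finite entropy. They also constructed $C_\infty$, their *breakpoint boundary*, for piecewise affine circle groups, and showed that it is not a quotient of the circle.
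- Mönch [Mö] identified the Poisson boundary of the chain induced on one dyadic orbit by the simple random walk on $F$, leaving aside the walk on the group.
- The nonamenability of $F$, proved by OpenAI (see [KL]), gives nontriviality for all nondegenerate measures but no description.

The identification theorems for cube complexes [NS, Fe] require finite dimension, and those of [EK] concern specially constructed measures of infinite support. To my knowledge, the Poisson boundary had not been identified for any finitely supported nondegenerate measure on $F$, $T$ or $V$.

### New results

**Theorem A.** *Let $\mu$ be any probability measure on $T$ with finite first moment. Then $C_\infty$ realises the Poisson boundary. If $\mu$ is supported on $F$, the same holds for the interval and line versions.*

There is no assumption of symmetry, nondegeneracy or transience. The theorem therefore covers all walks with finite first moment on all finitely generated subgroups of $T$. It becomes false if the first moment is replaced by all moments of order less than one (Section 5.3).

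**Theorem B.** *Let $\mu$ be a nondegenerate measure on $F$ with finite first moment. Then Kaimanovich's configuration boundary and his boundary of end fields are both the Poisson boundary.*

For a finite binary word $x$, let $e_x(z)=xz$ be the prefix map on the Cantor set $\{0,1\}^{\mathbb N}$. Let $M$ be the set of all prefix maps. Thompson's group $V$ consists of the homeomorphisms $g$ with $ge_x\in M$ for all but finitely many $x$. It acts by composition on the countable set $VM$.

**Theorem C.** *Let $\mu$ have finite entropy and finite logarithmic moment.*

1. *If $\mu$ is a measure on $T$ and $G$ preserves no probability measure on $S^1$, then $C_\infty$ is almost surely integer-valued and realises the Poisson boundary.*
2. *If $\mu$ is a measure on $V$ and $G$ preserves no probability measure on the Cantor set, then $w_nM$ almost surely converges pointwise to a set $M_\infty\subset VM$, and $M_\infty$ realises the Poisson boundary.*

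**Theorem D.** *Let $G\le\mathrm{PL}_+(S^1)$ be a countable group acting minimally and proximally, that is, all orbits are dense and every proper closed arc has arbitrarily short images. Let $\mu$ be nondegenerate, with finite entropy and finite mean number of breakpoints. Then the breakpoint boundary is the Poisson boundary.*

### Method

The scheme resembles Cuno and Sava-Huss's treatment of driftless walks on Baumslag–Solitar groups [CS]. They measure a group element by two quantities on different scales. The first, a distance in a tree, may grow linearly, but it costs little once the boundary is known. The second has exponential cost, but it grows sublinearly along the walk.

Our first quantity is the size $N$ of the tree diagram of $w_n$. Our second is the size $r$ of its overlap with the tree spanned by the future breakpoints. We show that, given $C_\infty$, there are only $(eN/r)^{O(r)}$ candidates for $w_n$, while $N=O(n)$ and $r=o(n)$.

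Reading the present configuration from the limit, away from revisited sites, is an idea from the study of wreath products [Er, LP, FS]. Those arguments locate the visited sites using the walk on a base group. Here the dyadic tree takes over that role.

## 2. Two general lemmas

A *boundary map* $\xi$ is a measurable, shift-invariant, $G$-equivariant map from sample paths to a standard Borel $G$-space. Thus $w_n^{-1}\cdot\xi$ is the value of $\xi$ on the walk with increments $g_{n+1},g_{n+2},\dots$. We say that $\xi$ *realises* the Poisson boundary if its target, with the law of $\xi$, is the Poisson boundary.

Kaimanovich's conditional entropy criterion states that, when $H(\mu)<\infty$, this happens if and only if $H(w_n\mid\xi)=o(n)$. See [K2, Theorem 4.6], and [FS] or [GKS, §2] for this formulation. We use a standard consequence.

**Lemma 1.** *Let $H(\mu)<\infty$. Suppose that for every $\varepsilon>0$ and all large $n$ there are sets $Q_n(\xi)\subset G$, depending measurably on $\xi$, with*
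$$|Q_n(\xi)|\le e^{\varepsilon n},\qquad \mathbb P(w_n\in Q_n(\xi))\ge1-\varepsilon .$$
*Then $\xi$ realises the Poisson boundary.*

*Proof.* Let $\Omega$ be the event $w_n\notin Q_n(\xi)$. Conditioning on whether it occurs gives
$$H(w_n\mid\xi)\le\log2+\varepsilon n+\sum_{i=1}^n\mathbb P(\Omega)H(g_i\mid\Omega).$$
By Gibbs' inequality, the $i$-th summand is at most $\mathbb E[-\mathbf 1_\Omega\log\mu(g_i)]$. Since $\log\mu(g_1)$ is integrable, this tends to $0$ with $\varepsilon$, uniformly in $i$ and $n$. ∎

Now let $G$ act on a countable set $X$, and assign a finite set $S(g)\subset X$ to each $g\in G$. Put
$$O_{j,k}=\bigcup_{i=j}^k w_{i-1}S(g_i),\qquad R_n=|O_{1,n}\cap O_{n+1,\infty}|.$$
The sets $O_{j,k}$ are versions of the inverted orbits of [BE].

**Lemma 2.**

(a) *If $\mathbb E|S(g_1)|<\infty$, then $\mathbb ER_n=o(n)$.*

(b) *If $X$ has no $G$-invariant mean, there are $\kappa_0>0$ and $\rho\in(0,1)$ such that, for all $m\ge0$ and all finite $Y,Y'\subset X$,*
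$$\mathbb E|Y\cap w_mY'|\le\kappa_0\,\rho^m\sqrt{|Y||Y'|}.\tag{1}$$
*If also $\mathbb E\log(1+|S(g_1)|)<\infty$, then $(R_n)$ is tight, and almost surely each $x\in X$ lies in $w_{i-1}S(g_i)$ for only finitely many $i$.*

*Proof.* (a) The sequence $a_n=\mathbb E|O_{1,n}|$ is subadditive, so $a_n/n$ has a limit $\alpha$. By inclusion–exclusion,
$$\mathbb E|O_{1,n}\cap O_{n+1,n+m}|=a_n-(a_{n+m}-a_m).$$
As $m\to\infty$, the left side increases to $\mathbb ER_n$. Hence $a_{n+m}-a_m$ converges, and averaging over $m=n,2n,\dots$ shows that its limit is $\alpha n$. Thus $\mathbb ER_n=a_n-\alpha n=o(n)$.

(b) Let $\pi$ be the representation on $\ell^2(X)$, and let $P=\sum_g\mu(g)\pi(g)$. Suppose that $P$ has spectral radius $1$. Then it has an approximate eigenvalue of modulus $1$, with approximate unit eigenvectors $f_i$, and
$$\langle P|f_i|,|f_i|\rangle\ge|\langle Pf_i,f_i\rangle|\to1.$$
So the $|f_i|$ are asymptotically invariant under $\operatorname{supp}\mu$, hence under $G$. A weak-$*$ cluster point of $|f_i|^2$ is then an invariant mean. This contradiction shows that the spectral radius is less than $1$, which gives (1).

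For $j\le n<k$,
$$|w_{j-1}S(g_j)\cap w_{k-1}S(g_k)|=|g_j^{-1}S(g_j)\cap g_{j+1}\cdots g_{k-1}S(g_k)|.$$
Let $\Omega_L$ be the event that $|S(g_i)|\le L\rho^{-|i-n|}$ for all $i$. By the logarithmic moment, $\mathbb P(\Omega_L)\to1$ as $L\to\infty$, uniformly in $n$. For each pair $(j,k)$, keep only the restrictions on $g_j$ and $g_k$, condition on these two increments, and apply (1). This gives
$$\mathbb E[R_n\mathbf 1_{\Omega_L}]\le\kappa_0L\sum_{j\le n<k}\rho^{(k-j)/2-1}.$$
The right side is bounded in $n$, so $(R_n)$ is tight.

Finally,
$$\mathbb P(x\in w_{i-1}S(g_i))\le\mathbb P(|S(g_1)|>\rho^{-i})+\kappa_0\rho^{i/2-1}$$
is summable in $i$, and the Borel–Cantelli lemma applies. ∎

An invariant mean on $X$ pushes forward to an invariant probability measure under any equivariant map to a compact $G$-space. This is how we shall verify the hypothesis of (b).

## 3. Jumps and trees

### 3.1 Configurations

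Let $G\le\mathrm{PL}_+(S^1)$ be countable, and let $X$ be a countable invariant set containing its breakpoints. A *configuration* is a function on $X$ whose values are $*$ or lie in the countable additive group generated by the jumps. Its support is the set where it is not $0$, including the points with value $*$.

The chain rule gives $C_{gh}(y)=C_g(y)+C_h(g^{-1}y)$. Hence, with the convention $a+*=*$, the formula
$$(g\cdot c)(gx)=C_g(gx)+c(x)\tag{2}$$
defines an action on configurations, and $C_\infty$ is a boundary map.

The next lemma recovers a map when some of its jumps are located in the range and the others in the domain.

**Lemma 3.** *Let $u,v:S^1\to\mathbb R$ be finitely supported, and let $x_0,y_0\in S^1$. At most one $g\in\mathrm{PL}_+(S^1)$ satisfies $gx_0=y_0$ and*
$$C_g(gx)=u(gx)+v(x)\qquad\text{for all }x\ne x_0.\tag{3}$$

*Proof.* Cut the domain at $x_0$ and the range at $y_0$, so that $g$ becomes a homeomorphism of $[0,1]$. Every finitely supported function on $(0,1)$ is the jump function of exactly one increasing piecewise affine homeomorphism of $[0,1]$. Let $h$ be the one with jumps $u$. The jump of $g$ at $x$ is $-C_g(gx)$, so $hg$ has jumps $-v$. This determines $hg$, and hence $g$. ∎

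The following lemma will supply the pair $(x_0,y_0)$ for circle groups. It is not needed for $F$.

**Lemma 4.** *If $\operatorname{supp}C_\infty$ is finite with positive probability, then $G$ is abelian or has a finite orbit in $X$.*

*Proof.* The finitely supported configurations form a countable invariant set. Let $\mathcal W$ be the finite nonempty set of those with maximal mass under the law of $C_\infty$. This law is $\mu$-stationary, so $g^{-1}\cdot\mathcal W\subset\mathcal W$ for $g\in\operatorname{supp}\mu$. Thus $\mathcal W$ is $G$-invariant.

Consider the points at which a member of $\mathcal W$ takes the value $*$, or two members differ. By (2), they form a finite invariant set. If this set is nonempty, we are done. Otherwise $G$ fixes a finitely supported real-valued configuration $c$.

Choose an increasing, locally piecewise affine map $\Delta:\mathbb R\to\mathbb R$ with jump $c(y)$ at every lift of $y$. If $f$ is a lift of an element of $G$, then $\Delta f$ and $\Delta$ have the same jumps. So $\Delta f=\beta_f\Delta$ for a unique $\beta_f\in\mathrm{Aff}_+(\mathbb R)$. The map $f\mapsto\beta_f$ is an injective homomorphism on the group of all lifts, in which translation by $1$ is central. The centraliser of a nontrivial element of $\mathrm{Aff}_+(\mathbb R)$ is abelian, so $G$ is abelian. ∎

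### 3.2 The dyadic tree

Write $y\in D\setminus\{0\}$ as $a/2^d\in(0,1)$ with $a$ odd, and set
$$I(y)=\big((a-1)2^{-d},\,(a+1)2^{-d}\big).$$
These are the open *standard dyadic intervals*. The children of $y$ are the midpoints of the two halves of $I(y)$. The root $0$ has the single child $1/2$.

A *tree* is a subset of $D$ that contains $0$ and is closed under taking parents. For a finite tree $A$, let $\partial A$ be the set of vertices outside $A$ whose parent is in $A$. The components of $S^1\setminus A$ are the intervals $I(y)$ with $y\in\partial A$. In particular, $|\partial A|=|A|$.

Call $g\in T$ *regular* at $y\neq0$ if it maps $I(y)$ affinely onto a standard dyadic interval, which is then $I(gy)$. Regularity passes to children and holds at all but finitely many vertices. Therefore
$$A(g)=\{0\}\cup\{y\ne0: g^{-1}\text{ is not regular at }y\}$$
is a finite tree. It encodes the range tree of the reduced diagram of $g$. Directly from the definition,
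$$A(g)=gA(g^{-1}),\qquad A(gh)\subset A(g)\cup gA(h).\tag{4}$$

The map $g$ sends each component of $S^1\setminus A(g^{-1})$ affinely onto a component of $S^1\setminus A(g)$, preserving the parent relation inside it. Consequently,
$$g\,\partial A(g^{-1})=\partial A(g),\qquad gB\text{ is a tree for every tree }B\supset A(g^{-1}).\tag{5}$$

### 3.3 The three versions of the cocycle

For a finite tree $A$, list the numbers $\log_2|I(y)|$, $y\in\partial A$, in cyclic order. Halving an interval increases their total variation by at most $2$, so this variation is at most $2|A|$. The slopes of $g^{-1}$ are ratios of such lengths for $A(g^{-1})$ and $A(g)$. Hence $\sum_y|C_g(y)|\le4|A(g)|$.

For $g\in F$, the interval version is obtained by replacing $C_g(0)$ with $0$.

To define the line version, let $\tau:(0,1)\to\mathbb R$ interpolate affinely the values $\tau(2^{-k})=1-k$ and $\tau(1-2^{-k})=k-1$, $k\ge1$. The jump of $\tau$ at $y$ is
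$$j(y)=\mathbf 1\{I(y)\text{ has right endpoint }1\}-\mathbf 1\{I(y)\text{ has left endpoint }0\}.$$
Set $j(0)=0$. The line version at $y\ne0$ is the jump of $\tau g^{-1}\tau^{-1}$ at $\tau(y)$, namely
$$C_g(y)+j(g^{-1}y)-j(y).$$
We give it the value $0$ at $0$. Since $g$ fixes the endpoints of $[0,1]$, we have $j(g^{-1}y)=j(y)$ for $y\notin A(g)$.

All three versions are thus cocycles, and each, again denoted $C_g$, satisfies
$$\operatorname{supp}C_g\subset A(g),\qquad\sum_y|C_g(y)|\le6|A(g)|.\tag{6}$$

## 4. The counting estimate

Fix $G\le T$ and a version of the cocycle, with its action (2). For a configuration $c$, let $[c]$ be the smallest tree containing its support. Define
$$\delta(g,c)=\big|A(g^{-1})\cap[g^{-1}\cdot c]\big|.$$

**Proposition 5.** *Suppose that $G$ has a finite orbit in $D$, or that $\operatorname{supp}c$ is infinite. There is a constant $\kappa$, depending only on $G$, such that for all integers $1\le r\le N$,*
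$$\#\{g\in G:|A(g)|\le N,\ \delta(g,c)\le r\}\le(eN/r)^{\kappa r}.$$

*Proof.* For such an element $g$, write
$$A=A(g),\quad A'=A(g^{-1}),\quad c'=g^{-1}\cdot c,\quad K=A\cap[c],\quad B=A'\cap[c'].$$
Both $K$ and $B$ are trees, with $|K|\le N$ and $|B|\le r$. We encode $g$ by data with few possible values.

*Step 1: $K$ has small boundary in $[c]$.* By (2), (5) and (6), the set $g(A'\cup[c'])$ is a tree containing $\operatorname{supp}c$. It therefore contains $[c]$.

Let $y\in\partial K\cap[c]=\partial A\cap[c]$. Then $g^{-1}y$ lies in $\partial A'$ by (5), and hence in $[c']$. Its parent lies in $A'\cap[c']=B$. So
$$g^{-1}(\partial K\cap[c])\subset\partial B,\qquad|\partial K\cap[c]|\le r.\tag{7}$$

*Step 2: counting $K$ and $B$.* We use the usual exploration argument for counting connected sets. Fix an enumeration of $D$ and accept the root. Repeatedly take the first unexamined vertex of $[c]$ whose parent has been accepted. Accept it if it belongs to $K$, and reject it otherwise.

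By (7), the procedure stops after at most $2N$ steps, with at most $r$ rejections. Given $c$, the times of the rejections determine $K$. The number of possible $K$ is therefore at most
$$\sum_{i\le r}\binom{2N}{i}\le(2eN/r)^r.$$
Exploring $B$ inside $D$ takes fewer than $2r$ steps, so there are at most $4^r$ possible $B$.

*Step 3: the jumps.* Put
$$U=K\setminus gB,\qquad u=c\,\mathbf 1_U,\qquad v(x)=C_g(gx)\mathbf 1_B(x).$$
We claim that $C_g(gx)=u(gx)+v(x)$ for every $x\in D$.

- For $x\in B$, this is the definition of $v$.
- For $x\notin A'$, all three terms vanish.
- For $x\in A'\setminus B$, we have $c'(x)=0$, so $C_g(gx)=c(gx)$ by (2). Either $gx\in U$, or $gx\notin[c]$ and this value is $0$.

In particular, $u$ does not take the value $*$.

The set $U$ arises from $K$ by deleting at most $r$ points. So, given $K$, there are at most $(eN/r)^r$ possible $u$. Given $B$, the function $v$ is an integer vector with at most $r$ coordinates and $\ell^1$-norm at most $6N$. There are at most
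$$2^r\binom{6N+r}{r}\le(14eN/r)^r$$
such vectors.

*Step 4: one value of $g$.* If $G$ has a finite orbit $\Phi\subset D$, fix $x_0\in\Phi$, taking $\Phi=\{0\}$ when $G\le F$. There are at most $|\Phi|$ possibilities for $y_0=gx_0$.

Otherwise $[c]$ is infinite, so there is a point $y_0\in\partial K\cap[c]$. By (7), $x_0=g^{-1}y_0$ lies in $\partial B$. Given $K$ and $B$, there are at most $r^2$ possible pairs $(x_0,y_0)$.

*Step 5: reconstruction.* For the circle and interval versions, $(u,v,x_0,y_0)$ determines $g$ by Lemma 3.

For the line version, the circle cocycle satisfies (3) with $u+j\mathbf 1_A$ and $v-j\mathbf 1_{A'}$ in place of $u$ and $v$. The support of $j$ consists of two descending rays, and a tree meets each in an initial segment. So there are at most $N^4$ possibilities for $(j\mathbf 1_A,j\mathbf 1_{A'})$, and these additional data determine $g$.

Finally, $\Lambda=(eN/r)^r$ satisfies $\Lambda\ge\max(e^r,N)$. Each factor above is therefore bounded by a fixed power of $\Lambda$. ∎

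## 5. Finite first moment

### 5.1 Proof of Theorem A

Finite first moment on a finitely generated group implies $H(\mu)<\infty$. By (4), it also implies $\mathbb E|A(g_1)|<\infty$.

If $G$ is abelian, the Poisson boundary is trivial by the Choquet–Deny theorem, and there is nothing to prove. Otherwise Proposition 5 applies almost surely to $c=C_\infty$. For $G\le F$ this is because $0$ is fixed, and in general it follows from Lemma 4.

Use the notation of Lemma 2 with $X=D$ and $S(g)=A(g)$. By (4), $A(w_n)\subset O_{1,n}$. The support of $w_n^{-1}\cdot C_\infty$ lies in the tree $\bigcup_{m\ge1}A(g_{n+1}\cdots g_{n+m})$. Applying (4) again,
$$w_n[w_n^{-1}\cdot C_\infty]\subset O_{n+1,\infty}.$$
It follows that
$$|A(w_n)|\le\sum_{i=1}^n|A(g_i)|,\qquad\delta(w_n,C_\infty)\le R_n.\tag{8}$$

Fix $L>\mathbb E|A(g_1)|$ and $\eta\in(0,1)$, and put
$$Q_n(c)=\{g\in G:|A(g)|\le\lceil Ln\rceil,\ \delta(g,c)\le\lceil\eta n\rceil\}.$$
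These sets depend measurably on $c$. By (8), the law of large numbers and Lemma 2(a), $\mathbb P(w_n\in Q_n(C_\infty))\to1$. By Proposition 5,
$$\frac1n\log|Q_n(C_\infty)|\le\kappa\eta\log\frac{eL}{\eta}+o(1),$$
with a deterministic error term. The main term tends to $0$ with $\eta$, so Lemma 1 applies. ∎

### 5.2 Proof of Theorem B

We use two known facts about nondegenerate $\mu$ on $F$. The chain $y_n=w_n^{-1}y$ on $D\setminus\{0\}$ is transient [K3, §3]. If $\mu$ has finite first moment, it converges almost surely to an end of the Schreier graph of the standard generators [S2, Theorem 1.1].

First we recall the usual stabilisation argument. The Green function of a Markov chain satisfies $\mathcal G(x,y)\le\mathcal G(y,y)$. Applying this to the chain $z\mapsto gz$ gives
$$\sum_n\mathbb P(y_n\in A(g_{n+1}))=\sum_x\mathbb P(x\in A(g_1))\sum_n\mathbb P(w_nx=y)\le\mathbb E|A(g_1)|\sum_n\mathbb P(w_ny=y)<\infty.$$
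Almost surely, therefore, there is $n_0$ such that $g_{n+1}^{-1}$ is regular at $y_n$ for all $n\ge n_0$. By (6), the interval and line versions of $C_\infty$ do not take the value $*$. The line version is Kaimanovich's configuration boundary, and it is maximal by Theorem A.

The end field is also a boundary map. It remains to show that it determines the interval version of $C_\infty$.

Write $y=a(y)2^{-d(y)}$ with $a(y)$ odd. Fix $k$ and a generator $s$. For all but finitely many $y$, the map $s$ is regular at the $k$-th ancestor of $y$, and then $a(sy)\equiv a(y)\pmod{2^k}$. So $a\bmod 2^k$ is constant on each component of the complement of some finite set in the Schreier graph. Hence the 2-adic limit
$$\theta(y)=\lim_{n\to\infty} a(y_n)\in\mathbb Z_2^\times$$
exists and is a function of the limit end of $(y_n)$.

For large $m$, there are integers $p_\pm\ge1$ with
$$w_{n_0}^{-1}(y\pm2^{-m})=y_{n_0}\pm2^{-d(y_{n_0})-p_\pm},\qquad p_--p_+=C_{w_{n_0}}(y)=C_\infty(y).$$
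By regularity, the first identity persists, with the same $p_\pm$, when $n_0$ is replaced by any $n\ge n_0$. Taking numerators and passing to the limit gives $\theta(y\pm2^{-m})=2^{p_\pm}\theta(y)\pm1$. Thus
$$2^{C_\infty(y)}=\frac{\theta(y-2^{-m})+1}{\theta(y+2^{-m})-1}\qquad\text{for all large }m.$$
So the end field determines $C_\infty$, and it too realises the Poisson boundary. ∎

### 5.3 The exponent in Theorem A is sharp

We adapt the non-stabilising lamplighter examples of [K1]. Take $t\in F$ with $t(x)>x$ on $(0,1)$. Choose a closed interval $J$ whose translates $t^iJ$ are disjoint and contain no breakpoint of $t$. Let $b\in F$ be nontrivial and supported in $J$, and put $b_i=t^ibt^{-i}$.

Let $\ell_1,\ell_2,\dots$ be independent, with $\mathbb P(\ell_k=m)$ proportional to $m^{-2}$ for $m\ge1$, and set $g_k=b_{-\ell_k}\cdots b_{-1}b_0t$. This element has word length $O(\ell_k)$. Its law has finite entropy and finite moments of all orders less than one. We have
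$$w_n=\Big(\prod_ib_i^{f_n(i)}\Big)t^n,\qquad f_n(i)=\#\{k\le n:k-1-\ell_k\le i\le k-1\}.$$

By the second Borel–Cantelli lemma, each $f_n(i)$ almost surely increases to infinity, in steps of at most one. On $t^iJ$, the configuration $C_{w_n}$ equals that of $b_i^{f_n(i)}$. Outside these intervals it equals $C_{t^n}$. Hence $C_\infty$ is almost surely constant.

However, $f_n(-1)-f_n(-2)=\#\{k\le n:\ell_k=k\}$ is a function of $w_n$ that stabilises to a nonconstant limit. So the Poisson boundary is nontrivial.

## 6. Proof of Theorem C

### 6.1 The group $T$

The set $D$ has no $G$-invariant mean, so Lemma 2(b) applies with $S(g)=A(g)$. Thus $C_{w_n}$ stabilises and $(R_n)$ is tight. An abelian group, or a group with a finite orbit, would preserve a probability measure on $S^1$. By Lemma 4, $\operatorname{supp}C_\infty$ is therefore almost surely infinite.

Given $\varepsilon>0$, choose $r$ with $\mathbb P(R_n>r)<\varepsilon/2$ for all $n$. The inequalities (8) require no moment assumption. Together with the logarithmic moment, they give $\log|A(w_n)|=o(n)$ almost surely. Apply Proposition 5 with this $r$ and $N=\lceil e^{\eta n}\rceil$, where $0<\kappa r\eta<\varepsilon$. The resulting sets satisfy Lemma 1. ∎

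### 6.2 The group $V$

Put $X=VM$ and $S(g)=gM\,\triangle\,M$. This set is finite; the construction goes back to Farley [Fa] and Hughes [Hu]. We have $S(gh)\subset S(g)\cup gS(h)$, so $|S(g)|$ is bounded by a multiple of the word length.

The map $\varphi\mapsto\varphi(000\cdots)$ from $X$ to the Cantor set is equivariant, so Lemma 2(b) applies. It shows that $w_nM$ converges pointwise to a set $M_\infty$, and that
$$|S(w_n)\cap(w_nM\,\triangle\,M_\infty)|\le R_n$$
is tight. Also $\log(1+|S(w_n)|)=o(n)$ almost surely.

Call $\varphi e_0$ and $\varphi e_1$ the *children* of $\varphi\in X$, and call $\varphi$ a *parent* of each. Say that $\Xi\subset X$ is *admissible* if it is closed under taking children and no element has two parents in $\Xi$. Every $gM$ is admissible, and hence so is $M_\infty$. As in Section 6.1, Lemma 1 reduces the theorem to the following estimate.

**Proposition 6.** *If $\Xi$ is admissible, at most $(N+r+2)^{6r+4}$ elements $g\in V$ satisfy*
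$$|S(g)|\le N,\qquad|S(g)\cap(gM\,\triangle\,\Xi)|\le r.$$

*Proof.* Identify $M$ with the binary tree of words. For a finite, possibly empty, prefix-closed set $A\subset M$, let $\partial A$ be the set of minimal words outside $A$. Then $|\partial A|=|A|+1$, and the corresponding cylinders partition the Cantor set.

The sets
$$A=M\setminus gM,\qquad A'=M\setminus g^{-1}M,\qquad K=A\setminus\Xi,\qquad B=A'\setminus g^{-1}\Xi$$
are prefix-closed. The hypotheses give $|A|,|A'|\le N$ and $|B|,|A\setminus K|\le r$. Moreover $g\,\partial A'=\partial A$, because both sides consist of the elements of $M\cap gM$ that have no parent in $M\cap gM$.

If $y\in\partial K\setminus\Xi$, then $y\in\partial A$, so $g^{-1}y\in\partial A'\setminus g^{-1}\Xi\subset\partial B$. There are thus at most $r+1$ such $y$. Exploring $K$ inside $M\setminus\Xi$, as in Proposition 5 but examining the root too, leaves at most $(N+r+2)^{r+1}$ possibilities for $K$.

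We obtain $A$ from $K$ by adding a boundary vertex at most $r$ times, which can be done in at most $(N+2)^r$ ways. There are at most $2^{2r+1}$ possibilities for $B$.

The maps $gx$, for $x\in\partial B$, determine $g$. If $x\notin A'$, then $x\in\partial A'$ and $gx\in\partial A$. If $x\in A'$, then $gx\in\Xi$, and $x$ has a descendant $x'\in\partial A'$ at distance at most $N$. In that case $gx$ is obtained from $gx'\in\partial A$ by passing at most $N$ times to the unique parent in $\Xi$. So each of these at most $r+1$ maps has at most $(N+1)^2$ possible values. Multiplying the bounds proves the proposition. ∎

## 7. Proof of Theorem D

There is no dyadic tree in this setting. We instead separate past breakpoints from future ones by an arc, and then use Lemma 3.

Put $S(g)=\operatorname{supp}C_g$ and $b=\mathbb E|S(g_1)|$. Write $J(x,t)$ for the open arc of radius $t$ about $x$. A check accent denotes objects attached to an independent walk with step law $\check\mu(g)=\mu(g^{-1})$.

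We use a theorem of Deroin, Kleptsyn and Navas [DKN], as recalled in [GKS, §1]. Under our hypotheses there is a unique $\mu$-stationary probability measure $\nu$ on $S^1$, and $w_n\nu\to\delta_\zeta$ almost surely, for a random point $\zeta$ with law $\nu$. By minimality, $\nu$ has full support and no atoms. The same holds for $\check\mu$.

In particular, $G$ preserves no probability measure on $S^1$. By Lemmas 2(b) and 4, estimate (1) holds, $C_{w_n}$ and $C_{\check w_n}$ stabilise, and $\operatorname{supp}C_\infty$ is almost surely infinite.

We repeatedly view the walk from time $n$. The sequences $(g_n^{-1},\dots,g_1^{-1})$ and $(g_{n+1},g_{n+2},\dots)$ are independent, and $g^{-1}S(g)=S(g^{-1})$. Writing $c_n=w_n^{-1}\cdot C_\infty$, we therefore have
$$\big(w_n^{-1},\,c_n,\,w_n^{-1}O_{1,n},\,w_n^{-1}O_{n+1,n+m}\big)\overset{\text{law}}{=}\big(\check w_n,\,C_\infty,\,\check O_{1,n},\,O_{1,m}\big).\tag{9}$$

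*Step 1: an arc separates past from future.* We first show that $w_nx\to\zeta$ in probability for each $x$. Fix $t\in(0,\frac12)$, and let $J_n=w_n^{-1}(S^1\setminus J(\zeta,t))$. Almost surely $\nu(J_n)\to0$, so the length of the arc $J_n$ tends to $0$.

Full support of $\check\nu$ gives a constant $a>0$, depending only on $t$, with $(w_n^{-1}\check\nu)(J_n)\ge a$. Since $\mathbb E[w_n^{-1}\check\nu]=\check\nu$, Markov's inequality yields
$$\limsup_n\mathbb P(x\in J_n)\le\check\nu(J(x,s))/a\qquad\text{for every }s>0.$$
Letting $s\to0$ proves the assertion.

By dominated convergence,
$$\mathbb E|w_{i-1}S(g_i)\setminus J(\zeta,t)|\le\sum_x\min\big\{\mathbb P(x\in S(g_1)),\,\mathbb P(w_{i-1}x\notin J(\zeta,t))\big\}\longrightarrow0.$$
Hence $\mathbb E|O_{1,m}\setminus J(\zeta,t)|=o(m)$, and likewise for the reflected walk. Since $\zeta\ne\check\zeta$ almost surely, (9) shows that for each fixed integer $L\geq2$,
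$$\frac1n\min_{\text{arcs }J}\big(|O_{1,n}\setminus J|+|O_{n+1,Ln}\cap J|\big)\longrightarrow0\quad\text{in probability.}\tag{10}$$

*Step 2: data that determine $w_n$.* Put
$$U_n=S(w_n)\setminus w_n\operatorname{supp}c_n,\qquad u_n=C_\infty\mathbf 1_{U_n},\qquad v_n=-C_{w_n^{-1}}\mathbf 1_{\operatorname{supp}c_n}.$$
By (2) and the identity $C_g(gx)=-C_{g^{-1}}(x)$, equation (3) holds for $w_n,u_n,v_n$.

Let $x_n$ be the first point of $\operatorname{supp}c_n\setminus w_n^{-1}O_{1,n}$ in a fixed enumeration of $X$. Both $U_n$ and the point $w_nx_n$ lie in $\operatorname{supp}C_\infty$. By Lemma 3, $C_\infty$ and the data $(U_n,v_n,x_n,w_nx_n)$ determine $w_n$.

The product $\check w_{j-1}^{-1}w_{k-1}$ has law $\mu^{*(j+k-2)}$, so (1) gives
$$\mathbb E|\check O_{1,\infty}\cap O_{1,\infty}|\le\kappa_0b\sum_{j,k\ge1}\rho^{j+k-2}<\infty.$$
Consequently the pair $(v_n,x_n)$, when computed from the right side of (9), is almost surely eventually constant. It takes values in a countable set. Given $\varepsilon>0$, there is thus a finite set $\mathcal D$ with $\mathbb P((v_n,x_n)\in\mathcal D)\ge1-\varepsilon/2$ for all large $n$.

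*Step 3: linearly many candidate breakpoints.* Let $G_n$ be the set of products $h_1\cdots h_n$ with
$$\prod_i\mu(h_i)\ge e^{-(H(\mu)+1)n},\qquad\sum_i|S(h_i)|\le(b+1)n.$$
Then $|G_n|\le e^{(H(\mu)+1)n}$ and $\mathbb P(w_n\in G_n)\to1$. The deterministic set
$$Z_n=\bigcup_{g\in G_n}\big(S(g)\cup\{gx:(v,x)\in\mathcal D\}\big)$$
has at most $e^{(H(\mu)+2)n}$ points for large $n$. By (1), we can fix $L$ so large that $\mathbb E|Z_n\cap O_{Ln+1,\infty}|\to0$.

Put $Y_n=Z_n\cap\operatorname{supp}C_\infty$, which is a function of $C_\infty$. With probability tending to one,
$$w_n\in G_n,\qquad Z_n\cap O_{Ln+1,\infty}=\varnothing,\qquad|Y_n|\le|O_{1,Ln}|\le(b+1)Ln.\tag{11}$$

*Step 4: counting.* Suppose that (11) holds and $(v_n,x_n)\in\mathcal D$. Then
$$w_nx_n\in Y_n,\qquad U_n\subset Y_n\cap O_{1,n}.$$
By (2), a point of $Y_n\setminus U_n$ lies in $w_n\operatorname{supp}c_n\subset O_{n+1,\infty}$, and hence in $O_{n+1,Ln}$.

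Fix $\eta\in(0,1)$. By (10), outside an event of probability $o(1)$, the set $U_n$ therefore differs in at most $\eta n$ points from the intersection of $Y_n$ with an arc. There are $O(n^2)$ such intersections.

Thus, for large $n$ and with probability at least $1-\varepsilon$, the data of Step 2 lie in a set determined by $C_\infty$, of size at most
$$O(n^3)\,|\mathcal D|\left(\frac{e(b+1)L}{\eta}\right)^{\eta n}.$$
For small $\eta$ and large $n$, this is at most $e^{\varepsilon n}$. Lemma 1 completes the proof. ∎
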